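\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title[A Jacobi equation in Alexandrov spaces]{A Jacobi equation\\
for the geodesics\\ of finite dimensional Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of a two-sided estimate for the action relative to a Kantorovich
potential, we prove that along almost every geodesic of a finite dimensional
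Alexandrov space the nearby geodesics obey a linear Jacobi equation, whose
coefficient is a matrix-valued measure. We also obtain a canonical parallel
transport, the second variation formula as an equality, and the almost
everywhere differentiability of the geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

On an $n$-dimensional Riemannian manifold, the geodesics close to a given
geodesic $\gamma$ are described to first order by the Jacobi equation
\begin{equation}\label{eq:jacobi}
J''+RJ=0.
\end{equation}
Here $J(t)\in\R^n$ is the infinitesimal displacement from $\gamma(t)$, read in a
parallel orthonormal frame, and $R(t)$ is the symmetric matrix which represents
${\rm Rm}(\cdot,\dot\gamma)\dot\gamma$ in that frame. The classical comparison
theorems are consequences of \eqref{eq:jacobi}, and so are the Jacobian estimates
for optimal transport maps \cite{CMS}.

Let now $(X,d)$ be a complete Alexandrov space of dimension $2\le n<\infty$ with
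curvature at least $\kappa$, possibly with boundary, endowed with the Hausdorff
measure $\cH^n$. We call \emph{segment} a minimizing curve with constant speed,
and \emph{geodesic} a curve which is locally a segment. We write $T_x$ for the
tangent cone at $x$, and $\log_xy\in T_x$ for the initial velocity of a segment
$[0,1]\to X$ from $x$ to $y$.\footnote{If there are several such segments, our
statements hold for each of them.} In this setting the comparison theorems are
taken as axioms, and one may ask whether the equation behind them survives. To our
knowledge this question was open even for general convex hypersurfaces of
$\R^{n+1}$.

Several parts of the Riemannian picture are known. The distance comes from a
metric tensor of class $BV$, and semiconcave functions have a second order
expansion almost everywhere \cite{OS,Per,AB}. Otsu \cite{Ot} obtained variation
fields along almost every segment issuing from a fixed point. Petrunin \cite{Pe1}
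constructed a parallel transport along every segment and proved a second variation
formula. His formula is an inequality in which curvature enters only through
$\kappa$, and both the formula and the transport require the choice of a
subsequence of scales. In \cite{Pe2} he deduced from it the trace of the Riccati
inequality along optimal transport. A parallel transport along flows of Sobolev
vector fields is constructed in \cite{CGP}. Finally, by the work of Kapovitch,
Lytchak and Petrunin \cite{KLP} and of Bru\`e, Mondino and Semola \cite{BMS}, when
$X$ has no boundary the geodesic flow is defined almost everywhere and preserves
the Liouville measure.

None of these results provides a coefficient $R$ for \eqref{eq:jacobi}. A
curvature tensor exists as a distribution \cite{G} (see \cite{OAI} for its relation
with triangle comparison) and, on smoothable spaces, as a measure \cite{LP}, but it
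is not clear how to restrict such an object to a curve. Nor is there a classical
differential equation to linearize, since the Christoffel symbols are only
measures and conical points may be dense in $X$.

We therefore work with the action. The segments used by an optimal transport form
an $n$-parameter Lipschitz family, which can be differentiated by Rademacher's
theorem. We show that on a short time interval the action, minus the increment of
the Kantorovich potential, is almost exactly a multiple of the squared deviation
from this family. Hence first order information on the family determines the
action to second order. This gives all the $2n$ independent Jacobi fields, and
triangle comparison then forces the coefficient of their equation to be a measure.

If $R$ is a Radon measure on an open interval with values in the symmetric
$n\times n$ matrices, we denote by $\cJ_R$ the $2n$-dimensional space of continuous
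distributional solutions of \eqref{eq:jacobi}.

\begin{definition}\label{def:jacobi}
Let $\gamma:[0,1]\to X$ be a nonconstant segment. A measure $R$ as above on $(0,1)$
is a \emph{Jacobi curvature along $\gamma$} if, for every $[s,t]\subset(0,1)$, one
can assign to each segment $\sigma:[s,t]\to X$ a field $J_\sigma\in\cJ_R$, with
$J_\gamma=0$, in such a way that as $\eps\to0$:
\begin{enumerate}
\item[-] uniformly over $r\in[s,t]$ and over all segments $\sigma,\bar\sigma$ whose
endpoints are within distance $\eps$ of $\gamma(s)$ and $\gamma(t)$,
\begin{equation}\label{eq:def}
d(\sigma(r),\bar\sigma(r))=|J_\sigma(r)-J_{\bar\sigma}(r)|+o(\eps);
\end{equation}
\item[-] for every $J\in\cJ_R$ there are segments $\sigma_\eps$, with endpoints
within distance $O(\eps)$ of $\gamma(s)$ and $\gamma(t)$, such that
$J_{\sigma_\eps}=\eps J+o(\eps)$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rmk:examples}
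The definition involves only the distance of $X$. Measures cannot be avoided: along
the meridians of a convex surface of revolution $dr^2+f(r)^2d\theta^2$ the normal
component of $R$ is $-f''/f$, where $f$ is merely concave, so $R$ may have atoms
and a Cantor part. Exceptional segments cannot be avoided either. If a hemisphere
is glued to a half cylinder, the normal displacement from the equator obeys the
nonlinear equation $j''+\max\{j,0\}=0$.
\end{remark}

By an \emph{optimal plan} we mean a probability measure $\Pi$ on the segments
$\gamma:[0,1]\to X$ such that the law of $(\gamma(0),\gamma(1))$ is an optimal
coupling for the cost $d^2$. We denote by $\mu_t$ the law of $\gamma(t)$. Our main
result is the following.

\begin{theorem}\label{thm:main}
Let $\Pi$ be an optimal plan such that $\mu_0$ and $\mu_1$ have compact support and
one of them is absolutely continuous with respect to $\cH^n$. Then, for
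$\Pi$-almost every nonconstant $\gamma$:
\begin{enumerate}
\item[(i)] There is a Jacobi curvature $R$ along $\gamma$, unique up to conjugation
by a constant orthogonal matrix. There is $e\in\R^n$ with $|e|=|\dot\gamma|$ such
that
\begin{equation}\label{eq:lower}
Re=0,\qquad R\ge\kappa\,\bigl(|e|^2I-e\otimes e\bigr)\,dt.
\end{equation}
\item[(ii)] For $r$ in a set $T\subset(0,1)$ of full measure, the cone
$T_{\gamma(r)}$ is Euclidean and there is a linear isometry
$P_r:\R^n\to T_{\gamma(r)}$ such that $P_re=\dot\gamma(r)$ and, for $\sigma$ as in
\eqref{eq:def},
\begin{equation}\label{eq:frame}
\log_{\gamma(r)}\sigma(r)=P_rJ_\sigma(r)+o(\eps).
\end{equation}
The parallel transport $P_tP_s^{-1}$ is uniquely determined by these properties.
\item[(iii)] Let $s<t$ belong to $T$. If $\log_{\gamma(s)}x=P_sa$ and
$\log_{\gamma(t)}y=P_tb$, then
\begin{multline}\label{eq:second}
\frac{d^2(x,y)}{t-s}=(t-s)|e|^2+2e\cdot(b-a)\\
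+\int_s^t|J'|^2\,dr-\int_s^tJ\cdot dR\,J+o\bigl(|a|^2+|b|^2\bigr),
\end{multline}
where $J$ is the unique element of $\cJ_R$ with $J(s)=a$ and $J(t)=b$.
\end{enumerate}
In particular, taking $\mu_0=\delta_p$, these properties hold along the segment
from $p$ to $q$ for every $p\in X$ and almost every $q\in X$.
\end{theorem}

Our second result concerns geodesics of arbitrary length. Let $\cG$ be the set of
nonzero vectors $v$, based at points with Euclidean tangent cone, which are the
initial velocity of a geodesic $\gamma_v:\R\to X$, and let
$\Phi_t(v):=\dot\gamma_v(t)$. We read vectors in the position-momentum coordinates
recalled in Section~\ref{sec:prelim}. If $X$ has no boundary, $\cG$ then becomes
locally a set of full measure in $\R^{2n}$, and differentiability is meant in the
classical sense, relative to this set.

\begin{theorem}\label{thm:flow}
Assume that $X$ has no boundary, and fix $t_0\in\R$. For Liouville almost every
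$v\in\cG$ the map $\Phi_{t_0}$ is differentiable at $v$, and its differential is
symplectic. Moreover there are a measure $R$ on $\R$ satisfying \eqref{eq:lower}
with $|e|=|v|$, and a linear isomorphism $w\mapsto J_w$ of $\R^{2n}$ onto $\cJ_R$,
such that
\begin{equation}\label{eq:flow}
d(\gamma_{v_1}(t),\gamma_{v_2}(t))=|J_{v_1-v_2}(t)|+o\bigl(|v_1-v|+|v_2-v|\bigr)
\end{equation}
as $v_1,v_2\to v$ in $\cG$, locally uniformly in $t\in\R$.
\end{theorem}

\begin{remark}
The measure $R$ records only the curvature that is felt along a typical geodesic.
For instance, on the boundary of a convex polytope it vanishes for almost every
$v$, while the curvature measure of \cite{LP} does not. We do not study here the
precise relation between the two objects.
\end{remark}

\section{Comparison and differentiability in Alexandrov spaces}\label{sec:prelim}

This section collects the known results that we use. For $\xi,\zeta\in T_x$ we set
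$\langle\xi,\zeta\rangle:=|\xi||\zeta|\cos\angle(\xi,\zeta)$, and we write
$|\xi-\zeta|$ for their distance in the cone. A point is \emph{regular} if $T_x$ is
isometric to $\R^n$. Semiconcave functions are understood to be locally Lipschitz.
A map between open subsets of Euclidean spaces is $DC$ if its components are
locally differences of convex functions. Finally $\sn_\kappa$ is the solution of
$f''+\kappa f=0$ with $f(0)=0$ and $f'(0)=1$.

\begin{theorem}[Local structure]\label{thm:structure}
The following properties hold.
\begin{enumerate}
\item[(i)] For two segments issuing from a point, the $\kappa$-comparison angle is
a nonincreasing function of their lengths. Adjacent angles at an interior point of
a segment add up to $\pi$. If a segment and a geodesic issue from the same point,
the distance between their endpoints is at most the one in the hinge with the same
lengths and angle in the model plane of curvature $\min\{\kappa,0\}$. The squared
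distance from a closed set is semiconcave.
\item[(ii)] For every $x$, uniformly over $y,z\in B(x,\eps)$,
\[
d(y,z)=|\log_xy-\log_xz|+o(\eps).
\]
Almost every point is regular, $\cH^n$ has density one at regular points, and the
interior points of a geodesic issuing from a regular point are regular.
\item[(iii)] The regular points are covered by countably many bi-Lipschitz charts
$\chi:V\to\chi(V)\subset\R^n$, between open sets, with semiconcave components and
with the following properties. At every regular $x\in V$ there is a linear
isomorphism $d_x\chi:T_x\to\R^n$ such that
\[
\chi(y)=\chi(x)+d_x\chi(\log_xy)+o(d(x,y)),
\]
and the scalar product which it induces on $\R^n$ depends continuously on the
regular point $x$. If $f$ is semiconcave, then $f\circ\chi^{-1}$ is $DC$.
\item[(iv)] If $f$ is semiconcave, then for almost every $x$ there are a linear
form $d_xf$ and a quadratic form $H$ on $T_x$ such that
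\[
f(y)=f(x)+d_xf(\log_xy)+\tfrac12H(\log_xy)+o(d^2(x,y)).
\]
\end{enumerate}
\end{theorem}

For (i) and (ii) we refer to \cite{BGP,AKP,OS}, the last assertion of (ii) being
due to Petrunin \cite{Pe1}. The charts in (iii) come from Otsu--Shioya \cite{OS}
and Perelman \cite{Per}, see also \cite{AB}. Statement (iv) is proved in
\cite{Per}.

We record two consequences of the hinge comparison in (i). For $x,y,z$ in a bounded
set,
\begin{multline}\label{eq:hinge}
d^2(y,z)\le d^2(x,y)-2\langle\log_xy,\log_xz\rangle\\
+\bigl(1+Cd^2(x,y)+Cd^2(x,z)\bigr)d^2(x,z).
\end{multline}
Also, if a geodesic $\sigma$ and a segment $\bar\sigma$ start from the same point,
then for bounded speeds and times
\begin{equation}\label{eq:exp}
d(\sigma(t),\bar\sigma(t))\le(1+Ct^2)\,t\,|\dot\sigma(0)-\dot{\bar\sigma}(0)|.
\end{equation}

Given a regular point $x\in V$ and $v\in T_x$, the \emph{momentum} of $v$ is the
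vector $p\in\R^n$ such that $p\cdot d_x\chi(\xi)=\langle v,\xi\rangle$ for all
$\xi\in T_x$. We use $(\chi(x),p)$ as coordinates of $v$. The Liouville measure is
the product of $\cH^n$ with the Lebesgue measure on the tangent spaces, and in
these coordinates it is the Lebesgue measure.

\begin{theorem}[Typical geodesics]\label{thm:typical}
\leavevmode
\begin{enumerate}
\item[(i)] If $\Pi$ is as in Theorem~\ref{thm:main}, then $\mu_t\ll\cH^n$ for every
$t\in(0,1)$.
\item[(ii)] If $X$ has no boundary, then $\cG$ has full Liouville measure, and this
measure is preserved by each $\Phi_t$.
\end{enumerate}
\end{theorem}

The first statement is due to Figalli and Juillet \cite{FJ}. The second one
combines \cite{KLP} and \cite{BMS}.

\section{Monotone families and the expansion of the action}\label{sec:action}

In this section we compute the action to second order near any segment at which
the transport is differentiable. For $s<t$ set
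\[
c_{s,t}(x,y):=\frac{d^2(x,y)}{2(t-s)}.
\]
If $r<s<t$, then $c_{r,t}(x,z)\le c_{r,s}(x,y)+c_{s,t}(y,z)$, with equality when
$x,y,z$ are the positions of a segment at the times $r,s,t$.

\begin{definition}
A compact set $\cF$ of segments $\eta:[0,1]\to X$ is a \emph{monotone family} if
there is a continuous $\psi_0:\cF\to\R$ such that, setting
$\psi_t(\eta):=\psi_0(\eta)+\frac t2|\dot\eta|^2$,
\[
\psi_1(\bar\eta)-\psi_0(\eta)\le c_{0,1}(\eta(0),\bar\eta(1))
\qquad\text{for all }\eta,\bar\eta\in\cF.
\]
We write $\cF_t:=\{\eta(t):\eta\in\cF\}$.
\end{definition}

By Kantorovich duality \cite[Theorem 5.10]{V}, the support of a plan as in
Theorem~\ref{thm:main} is a monotone family. So is the set of all segments issuing
from a fixed point with speed at most a given constant: take $\psi_0=0$.

Fix a monotone family, and for $t\in(0,1)$ define the semiconcave potential
\[
u_t(y):=\min_{\eta\in\cF}\bigl\{\psi_0(\eta)+c_{0,t}(\eta(0),y)\bigr\}.
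\]
By the triangle inequality for $c$, every $\eta\in\cF$ satisfies
\begin{equation}\label{eq:sandwich}
\psi_1(\eta)-c_{t,1}(y,\eta(1))\le u_t(y)\le\psi_0(\eta)+c_{0,t}(\eta(0),y),
\end{equation}
and both bounds equal $\psi_t(\eta)$ at $y=\eta(t)$. As in the classical field
theory of the calculus of variations, we introduce the \emph{excess}
\[
E_{s,t}(x,y):=c_{s,t}(x,y)+u_s(x)-u_t(y).
\]
It is nonnegative, it is additive along segments, and
\begin{equation}\label{eq:subadd}
E_{r,t}(x,z)\le E_{r,s}(x,y)+E_{s,t}(y,z).
\end{equation}

Below, all points stay in a fixed bounded set, and all times other than $0$ and $1$
in a fixed compact subinterval of $(0,1)$. The constants $C$ may depend on these
sets, on $\kappa$ and on $\cF$.

\begin{lemma}[Two-sided estimate of the excess]\label{lem:excess}
Let $\eta\in\cF$, $s<t$, $h:=t-s$ and $\delta:=d(y,\eta(t))$. Then
\begin{equation}\label{eq:excess}
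(1-Ch)\,\delta^2\le2h\,E_{s,t}(\eta(s),y)\le(1+Ch+C\delta^2)\,\delta^2.
\end{equation}
The same bounds hold for $E_{s,t}(x,\eta(t))$, with $\delta:=d(x,\eta(s))$.
\end{lemma}

\begin{proof}
Set $E:=E_{s,t}(\eta(s),y)$. By \eqref{eq:sandwich},
\begin{align}
E&\le c_{s,t}(\eta(s),y)+c_{t,1}(y,\eta(1))-c_{s,1}(\eta(s),\eta(1)),
\label{eq:Eup}\\
E&\ge c_{0,s}(\eta(0),\eta(s))+c_{s,t}(\eta(s),y)-c_{0,t}(\eta(0),y).
\label{eq:Elow}
\end{align}
We estimate the first two terms in \eqref{eq:Eup} by \eqref{eq:hinge}, with vertex
$\eta(t)$. The terms of order zero cancel, and so do the terms of order one,
because adjacent angles add up to $\pi$. What remains is
\[
E\le(1+Ch^2+C\delta^2)\frac{\delta^2}{2h}+C\delta^2,
\]
which is the upper bound.

Since $E\ge0$, in the lower bound we may assume that $h$ is small. In the model
plane of curvature $\min\{\kappa,0\}$ draw a segment $\tilde\eta$ with the same
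speed as $\eta$. Choose $\tilde y$ so that the segment from $\tilde\eta(s)$ to
$\tilde y$ has the same length, and forms the same angle with $\tilde\eta$, as a
segment from $\eta(s)$ to $y$ does with $\eta$. The two adjacent hinges at
$\eta(s)$ give
\[
d(\eta(0),y)\le d(\tilde\eta(0),\tilde y),\qquad
\delta\le\tilde\delta:=d(\tilde\eta(t),\tilde y).
\]
Hence $E\ge f(\tilde y)$, where $f$ is the right-hand side of \eqref{eq:Elow}
computed in the model plane. The function $f$ vanishes at $\tilde\eta(t)$ together
with its gradient, and its Hessian is at least $1/h-C$ on the bounded convex region
under consideration. Therefore $2hE\ge(1-Ch)\tilde\delta^2\ge(1-Ch)\delta^2$.

We have used only \eqref{eq:sandwich} and $E\ge0$. Both are preserved if we reverse
the segments and replace $u_t,\psi_t$ by $-u_{1-t},-\psi_{1-t}$. This proves the
last assertion.
\end{proof}

The next lemma is a form of Mather's shortening principle, see
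\cite[Chapter 8]{V} and, for Alexandrov spaces, \cite{FJ}.

\begin{lemma}[Lipschitz regularity of the family]\label{lem:lip}
Let $\eta,\bar\eta\in\cF$ and $\delta(t):=d(\eta(t),\bar\eta(t))$. For all $s,t$,
\begin{equation}\label{eq:lip}
(1-C|t-s|)\,\delta^2(t)\le\bigl(1+C|t-s|+C\delta^2(s)\bigr)\,\delta^2(s).
\end{equation}
In particular $\eta(s)$ determines $\eta$, and $\eta(s)\mapsto\eta(t)$ is a
bi-Lipschitz map from $\cF_s$ to $\cF_t$, with constants locally uniform in
$s,t\in(0,1)$.
\end{lemma}

\begin{proof}
If $s<t$, Lemma~\ref{lem:excess} estimates $E_{s,t}(\eta(s),\bar\eta(t))$ from both
sides in terms of $\delta(t)$, and also in terms of $\delta(s)$. This gives
\eqref{eq:lip} for either order of the times. The rest follows by iterating
\eqref{eq:lip} on finitely many short intervals.
\end{proof}

\begin{definition}\label{def:diff}
Let $\gamma\in\cF$ be such that $\gamma(1/2)$ is regular. Identify
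$T_{\gamma(1/2)}$ with $\R^n$ and set $\alpha(\eta):=\log_{\gamma(1/2)}\eta(1/2)$.
Let $D_\gamma$ be the set of $t\in(0,1)$ such that $\gamma(t)$ is regular and, for
some linear isomorphism $L_t:\R^n\to T_{\gamma(t)}$,
\begin{equation}\label{eq:Lt}
\log_{\gamma(t)}\eta(t)=L_t\alpha(\eta)+o(|\alpha(\eta)|)
\qquad\text{as }\eta\to\gamma\text{ in }\cF.
\end{equation}
We say that $\cF$ is \emph{differentiable at $\gamma$} if $D_\gamma$ is dense in
$(0,1)$ and
\begin{equation}\label{eq:dense}
\dist(a,\alpha(\cF))=o(|a|)\qquad\text{as }a\to0\text{ in }\R^n.
\end{equation}
\end{definition}

For the rest of this section we assume that $\cF$ is differentiable at $\gamma$. We
label points by the nearest member of the family: given $y\in X$, we choose
$\eta\in\cF$ minimizing $d(y,\eta(t))$ and we set $\alpha_t(y):=\alpha(\eta)$. By
Lemma~\ref{lem:lip} we have $\alpha_t(\eta(t))=\alpha(\eta)$ and
$|\alpha_t(y)|\le Cd(y,\gamma(t))$.

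\begin{lemma}[Coordinates along $\gamma$]\label{lem:coord}
There is a locally Lipschitz map $Y:(0,1)\to GL(n,\R)$, with $U:=Y'Y^{-1}$
symmetric almost everywhere, such that for $y,z\in B(\gamma(t),\eps)$
\begin{gather}
\dist(y,\cF_t)=o(\eps),\label{eq:full}\\
d(y,z)=\bigl|Y(t)\bigl(\alpha_t(y)-\alpha_t(z)\bigr)\bigr|+o(\eps),\label{eq:dist}
\end{gather}
uniformly in $y,z$ and locally uniformly in $t$. For each $t\in D_\gamma$ the map
$P_t:=L_tY(t)^{-1}$ is an isometry, and
\begin{equation}\label{eq:log}
\log_{\gamma(t)}y=P_tY(t)\alpha_t(y)+o(\eps).
\end{equation}
\end{lemma}

\begin{proof}
For $t\in D_\gamma$ set $G(t):=L_t^TL_t$. By \eqref{eq:Lt} and
Theorem~\ref{thm:structure}(ii), if $\alpha(\eta)$ and $\alpha(\bar\eta)$ are
$O(\eps)$, then
\begin{equation}\label{eq:G}
d(\eta(t),\bar\eta(t))=\bigl|G(t)^{1/2}(\alpha(\eta)-\alpha(\bar\eta))\bigr|
+o(\eps).
\end{equation}
Together with \eqref{eq:lip} and \eqref{eq:dense}, this gives
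$(1-C|t-s|)G(t)\le(1+C|t-s|)G(s)$ for $s,t\in D_\gamma$. So $G$ extends to a
locally Lipschitz, positive definite function on $(0,1)$, with $G(1/2)=I$. Using
\eqref{eq:lip} to compare an arbitrary time with the closest point of a fine finite
subset of $D_\gamma$, we see that \eqref{eq:G} holds locally uniformly in
$t\in(0,1)$.

Let $Y$ solve $Y'=\frac12YG^{-1}G'$ with $Y(1/2)=I$. Both $Y^TY$ and $G$ solve
\[
Z'=\tfrac12G'G^{-1}Z+\tfrac12ZG^{-1}G',\qquad Z(1/2)=I,
\]
so $Y^TY=G$. It follows that $U=\frac12Y^{-T}G'Y^{-1}$ is symmetric and that $P_t$
is an isometry.

To prove \eqref{eq:full}, let $\eps_k\to0$ and $t_k\to t\in(0,1)$. A subsequence of
$(X,d/\eps_k,\gamma(t_k))$ converges in the pointed Gromov--Hausdorff sense to a
space of nonnegative curvature and dimension at most $n$. By \eqref{eq:dense} and
\eqref{eq:G}, the sets $\cF_{t_k}$ subconverge to an isometric copy of $\R^n$ in
this space. By the splitting theorem this copy is the whole space, which proves
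\eqref{eq:full}. Now \eqref{eq:dist} follows from \eqref{eq:G}, and \eqref{eq:log}
follows from \eqref{eq:Lt} and Theorem~\ref{thm:structure}(ii).
\end{proof}

We define
\[
N_{s,t}:=\int_s^t(Y^TY)^{-1}\,dr,\qquad
Q_{s,t}(a):=\tfrac12\,a\cdot N_{s,t}^{-1}a.
\]
For $s<t$, the number $Q_{s,t}(b-a)$ is the minimum of
$\frac12\int_s^t|Y\beta'|^2\,dr$ over the paths $\beta$ in $\R^n$ from $a$ to $b$.
The unique minimizer is
\begin{equation}\label{eq:beta}
\beta(r)=a+N_{s,r}N_{s,t}^{-1}(b-a).
\end{equation}

\begin{proposition}[Expansion of the excess]\label{prop:expansion}
Fix $0<s<t<1$. Let $x\in B(\gamma(s),\eps)$, $y\in B(\gamma(t),\eps)$,
$a:=\alpha_s(x)$ and $b:=\alpha_t(y)$. Then
\begin{equation}\label{eq:expansion}
E_{s,t}(x,y)=Q_{s,t}(b-a)+o(\eps^2),
\end{equation}
and every segment $\sigma:[s,t]\to X$ from $x$ to $y$ satisfies
\begin{equation}\label{eq:traj}
d(\sigma(r),\gamma(r))=O(\eps),\qquad\alpha_r(\sigma(r))=\beta(r)+o(\eps),
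\end{equation}
with $\beta$ as in \eqref{eq:beta}. The errors are uniform in $x$, $y$, $\sigma$
and $r\in[s,t]$.
\end{proposition}

\begin{proof}
\emph{Step 1: Short intervals.} Set $h:=t-s$. For every $\eta\in\cF$ and every
small $\tau>0$, \eqref{eq:subadd} gives
\begin{align}
E_{s,t}(x,y)&\ge E_{s-\tau,t}(\eta(s-\tau),y)-E_{s-\tau,s}(\eta(s-\tau),x),
\label{eq:shift1}\\
E_{s,t}(x,y)&\le E_{s+\tau,t}(\eta(s+\tau),y)+E_{s,s+\tau}(x,\eta(s+\tau)).
\label{eq:shift2}
\end{align}
Take for $\eta$ the segment which defines $\alpha_s(x)$. By Lemma~\ref{lem:coord},
\[
d(x,\eta(s))=o(\eps),\qquad\delta:=d(y,\eta(t))=|Y(t)(b-a)|+o(\eps).
\]
Hence, for fixed $\tau$, Lemma~\ref{lem:excess} shows that the last terms in
\eqref{eq:shift1} and \eqref{eq:shift2} are $o(\eps^2)$, and that
\[
\frac{1-C(h+\tau)}{2(h+\tau)}\,\delta^2-o(\eps^2)\le E_{s,t}(x,y)
\le\frac{1+Ch}{2(h-\tau)}\,\delta^2+o(\eps^2).
\]
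Since $Y$ is locally Lipschitz, $2hQ_{s,t}(b-a)$ and $|Y(t)(b-a)|^2$ agree up to a
relative error $Ch$. As $\tau$ is arbitrary, we obtain
\begin{equation}\label{eq:short}
|E_{s,t}(x,y)-Q_{s,t}(b-a)|\le Ch\,Q_{s,t}(b-a)+o(\eps^2),
\end{equation}
where $C$ does not depend on $s$ and $t$.

\medskip
\emph{Step 2: The upper bound.} Fix a partition $s=r_0<\dots<r_m=t$, and let $h$
now denote its mesh. By \eqref{eq:dense} there are points $x_0=x$,
$x_i\in\cF_{r_i}$ for $0<i<m$, and $x_m=y$, with
$\alpha_{r_i}(x_i)=\beta(r_i)+o(\eps)$. Applying \eqref{eq:short} on each interval
of the partition, and then \eqref{eq:subadd}, we get
\[
E_{s,t}(x,y)\le(1+Ch)\,Q_{s,t}(b-a)+o(\eps^2).
\]
Since the partition is arbitrary, this is the upper bound in \eqref{eq:expansion}.
In particular $E_{s,t}(x,y)\le\Lambda\eps^2$ for small $\eps$, with $\Lambda$
depending on $s$ and $t$.

\medskip
\emph{Step 3: The lower bound.} The excess is nonnegative and additive along
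$\sigma$, so it is at most $\Lambda\eps^2$ on every subinterval. Let $h$ be small
and $s\le r<r'\le\min\{t,r+h\}$. We apply \eqref{eq:shift1} to the pair
$\sigma(r),\sigma(r')$ with $\tau=h$. By Lemma~\ref{lem:excess} we find, for every
$\eta\in\cF$,
\begin{equation}\label{eq:equi}
d^2(\sigma(r'),\eta(r'))\le Ch\Lambda\eps^2+Cd^2(\sigma(r),\eta(r)).
\end{equation}
Taking $\eta=\gamma$ and iterating finitely many times, we get the first estimate
in \eqref{eq:traj}. We may therefore apply \eqref{eq:short} to the points
$\sigma(r_i)$, for a partition of mesh $h$ as in Step 2. With
$a_i:=\alpha_{r_i}(\sigma(r_i))$,
\begin{align*}
E_{s,t}(x,y)&\ge(1-Ch)\sum_iQ_{r_i,r_{i+1}}(a_{i+1}-a_i)-o(\eps^2)\\
&\ge(1-Ch)\,Q_{s,t}(b-a)-o(\eps^2).
\end{align*}
This completes the proof of \eqref{eq:expansion}.

\medskip
\emph{Step 4: The trajectory.} Fix $r\in(s,t)$ and set $w:=\alpha_r(\sigma(r))$.
By additivity and \eqref{eq:expansion},
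\[
Q_{s,r}(w-a)+Q_{r,t}(b-w)=Q_{s,t}(b-a)+o(\eps^2).
\]
The left-hand side is a strictly convex quadratic function of $w$, which attains
its minimum $Q_{s,t}(b-a)$ at $\beta(r)$. Thus $w=\beta(r)+o(\eps)$. Finally, take
in \eqref{eq:equi} the segment $\eta$ which defines $\alpha_r(\sigma(r))$. By
Lemma~\ref{lem:coord},
\[
|\alpha_{r'}(\sigma(r'))-\alpha_r(\sigma(r))|\le C\sqrt{h\Lambda}\,\eps+o(\eps),
\]
uniformly for $r'$ as above. As $h$ is arbitrary, the second estimate in
\eqref{eq:traj} is uniform in $r$.
\end{proof}

\section{Existence and uniqueness of the Jacobi curvature}\label{sec:proof}

\begin{proposition}[The Jacobi equation]\label{prop:jacobi}
Let the monotone family $\cF$ be differentiable at the nonconstant segment
$\gamma$, and let $Y$, $U$, $P_t$ be as in Lemma~\ref{lem:coord}. Then the
distribution
\begin{equation}\label{eq:riccati}
R:=-U'-U^2
\end{equation}
is a measure and a Jacobi curvature along $\gamma$. It satisfies \eqref{eq:lower}
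for a vector $e$ such that $P_re=\dot\gamma(r)$ for all $r\in D_\gamma$, and
\eqref{eq:frame} holds at these times. For $s<t$ the map $J\mapsto(J(s),J(t))$ is
an isomorphism from $\cJ_R$ to $\R^{2n}$.
\end{proposition}

\begin{proof}
\emph{Step 1: The space of fields.} Let $\cJ$ be the $2n$-dimensional space of the
functions
\[
J(r)=Y(r)\bigl(a+N_{1/2,r}\,k\bigr),\qquad a,k\in\R^n.
\]
Equivalently, $J$ is locally Lipschitz and $Y^T(J'-UJ)$ is a constant $k$. An
element of $\cJ$ is determined by its values at two distinct times, and these can
be prescribed freely. Since $U$ and $N$ are symmetric, the Wronskian
\begin{equation}\label{eq:wronskian}
J_1'\cdot J_2-J_1\cdot J_2'=k_1\cdot a_2-a_1\cdot k_2
\end{equation}
is constant.

For a segment $\sigma:[s,t]\to X$ set $J_\sigma:=Y\beta\in\cJ$, with $\beta$ as in
Proposition~\ref{prop:expansion}. Then \eqref{eq:def} and \eqref{eq:frame} follow
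from \eqref{eq:traj}, \eqref{eq:dist} and \eqref{eq:log}. By \eqref{eq:dense} we
can prescribe the labels of the endpoints up to $o(\eps)$. Hence both requirements
of Definition~\ref{def:jacobi} hold with $\cJ$ in place of $\cJ_R$.

\medskip
\emph{Step 2: The tangential direction.} If $f$ is affine, then
$\sigma_\eps(r):=\gamma(r+\eps f(r))$ is a segment on $[s,t]$ for small $\eps$. By
\eqref{eq:frame}, $J_{\sigma_\eps}(r)/\eps$ tends to $f(r)P_r^{-1}\dot\gamma(r)$
for $r\in D_\gamma\cap[s,t]$. Since $D_\gamma$ is dense and $[s,t]$ is arbitrary,
there is $e\in\cJ$ such that $P_re(r)=\dot\gamma(r)$ on $D_\gamma$, and
$r\mapsto re(r)$ also belongs to $\cJ$. By \eqref{eq:wronskian}, for every
$J\in\cJ$ there are constants $w_0,w_1$ such that
\[
e'\cdot J-e\cdot J'=w_0,\qquad e\cdot J+rw_0=w_1.
\]
Differentiating the second identity and using the first, we get $e'\cdot J=0$
almost everywhere. Thus $e$ is a constant vector, of norm $\ell:=|\dot\gamma|$.
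Moreover $Y^TUe$ is constant, so $(Ue)'=-U^2e$, that is, $Re=0$.

\medskip
\emph{Step 3: Comparison.} Set $K(s,r):=Y(r)N_{s,r}Y(s)^T$, and let $\xi$ be a unit
vector orthogonal to $e$. We claim that, for every $s$ and small $h>0$,
\begin{equation}\label{eq:rauch}
|K(s,s+h)\xi|\le\frac{\sn_\kappa(\ell h)}{\ell}
=h-\frac{\kappa\ell^2}{6}h^3+O(h^5).
\end{equation}
The field $J:=K(s,\cdot)\xi$ belongs to $\cJ$ and vanishes at $s$, and
$J(s+h)/h\to\xi$ as $h\to0$. Take segments $\sigma_\eps:[s,t]\to X$ issuing from
$\gamma(s)$ with $J_{\sigma_\eps}=\eps J+o(\eps)$. Along a subsequence their speed
is $\ell+\eps\lambda+o(\eps)$ for some $\lambda\in\R$. Let $\mu\in\R$. The triangle
inequality for the points $\gamma(s)$, $\sigma_\eps(s+h)$ and
$\gamma(s+h+\eps\mu h)$ gives in the limit
\[
|J(s+h)-\mu he|\ge|\lambda-\mu\ell|\,h.
\]
Squaring and letting $\mu\to\pm\infty$, we find $J(s+h)\cdot e=\lambda\ell h$.
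Since $\xi\cdot e=0$, this forces $\lambda=0$. By the law of cosines, the
$\kappa$-comparison angle at $\gamma(s)$ between $\gamma(s+h)$ and
$\sigma_\eps(s+h)$ is therefore
\[
\eps\,\frac{|J(s+h)|}{\sn_\kappa(\ell h)}+o(\eps).
\]
By Theorem~\ref{thm:structure}(i) the quotient is nonincreasing in $h$. It tends to
$1/\ell$ as $h\to0$, and \eqref{eq:rauch} follows.

\medskip
\emph{Step 4: $R$ is a measure.} Put $t:=s+h$ and $M(t,r):=Y(t)Y(r)^{-1}$, so that
\[
K(s,t)=\int_s^tM(t,r)M(s,r)^T\,dr,\qquad\partial_tM(t,r)=U(t)M(t,r).
\]
For $r,r'\in[s,t]$ we have
\[
M(r',r)=I+\int_r^{r'}U+\tfrac12(r'-r)^2U(s)^2+\rho,
\]
where $\rho=O(h^2)$ locally uniformly in $s$, and $\rho=o(h^2)$ if $s$ is a
Lebesgue point of the locally bounded function $U$. Multiplying and integrating, by
the symmetry of $U$ we obtain
\[
K(s,s+h)=hI+\int_s^{s+h}(2r-2s-h)\,U(r)\,dr+\frac{h^3}{6}U(s)^2+h^3\rho_h(s),
\]
where $\rho_h\to0$ in $L^1_{\rm loc}$ by dominated convergence. The integral term,
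multiplied by $6/h^3$, converges to $U'$ as a distribution in $s$. Hence
\[
\frac6{h^3}\bigl(hI-K(\cdot,\cdot+h)\bigr)\to R
\qquad\text{in the sense of distributions,}
\]
and \eqref{eq:rauch} yields $\xi\cdot R\xi\ge\kappa\ell^2$. Since $R$ is symmetric
and $Re=0$, this proves \eqref{eq:lower}. In particular $R$ is a Radon measure and
$U\in BV_{\rm loc}$.

Now, if $J$ is locally Lipschitz and $m:=J'-UJ$, the product rule gives
\[
m'+Um=J''+RJ.
\]
The left-hand side vanishes if and only if $Y^Tm$ is constant. Since the elements
of $\cJ_R$ are locally Lipschitz, we conclude that $\cJ=\cJ_R$.
\end{proof}

\begin{lemma}[Rigidity of the frame]\label{lem:unique}
Let $R,\tilde R$ be symmetric matrix-valued Radon measures on an open interval, and
let $J\mapsto\tilde J$ be a linear isomorphism from $\cJ_R$ to $\cJ_{\tilde R}$
such that $|\tilde J(r)|=|J(r)|$ for all $J$ and $r$. Then there is a constant
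orthogonal matrix $O$ such that $\tilde J=OJ$ and $\tilde R=ORO^T$.
\end{lemma}

\begin{proof}
The evaluation $J\mapsto J(r)$ is onto for each $r$. So $\tilde J(r)=O(r)J(r)$,
where $O(r)$ is orthogonal and locally Lipschitz in $r$. Wronskians of solutions
are constant, and the Wronskian of $\tilde J_1,\tilde J_2$ minus that of $J_1,J_2$
equals $2\,O^TO'J_1\cdot J_2$. This expression is therefore a bilinear form on
$\cJ_R$ which does not depend on time. For almost every $r$, its kernel contains
all solutions vanishing at $r$. For two distinct and sufficiently close times these
subspaces span $\cJ_R$. Hence the form is zero and $O'=0$. It follows that
$\tilde ROJ=ORJ$ for all $J\in\cJ_R$, which gives the last identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cF$ be the support of $\Pi$, and fix $t\in(0,1)$. By Lemma~\ref{lem:lip}, the
map $\eta(1/2)\mapsto\eta(t)$, read in the charts of
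Theorem~\ref{thm:structure}(iii), is bi-Lipschitz between Borel subsets of $\R^n$.
Almost every point of its domain is a density point at which the map has an
invertible differential. Since $\mu_{1/2}$ and $\mu_t$ are absolutely continuous,
for $\Pi$-almost every $\gamma$ condition \eqref{eq:dense} holds, $t\in D_\gamma$,
and $u_t$ has a second order expansion at $\gamma(t)$ as in
Theorem~\ref{thm:structure}(iv).

By Fubini's theorem, for $\Pi$-almost every $\gamma$ these properties hold for
almost every $t$. Fix such a $\gamma$, nonconstant. Then
Proposition~\ref{prop:jacobi} applies. Let $T$ be the set of these times, with the
atoms of $R$ removed. This proves the existence statements in (i) and (ii).

Let $\tilde R$ be another Jacobi curvature along $\gamma$, with fields
$\tilde J_\sigma$, and fix $[s,t]\subset(0,1)$. For $J$ in a countable dense subset
of $\cJ_R$ choose $\sigma_\eps$ with $J_{\sigma_\eps}=\eps J+o(\eps)$. Along a
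diagonal sequence, $\tilde J_{\sigma_\eps}/\eps$ converges to some $\tilde J$. By
\eqref{eq:def}, the map $J\mapsto\tilde J$ preserves $|J(r)|$ and $|J_1(r)-J_2(r)|$
for $r\in[s,t]$. It thus extends to an isometry for the norm of $L^2(s,t)$ which
fixes the origin, and hence to a linear isomorphism. Lemma~\ref{lem:unique} gives
$\tilde J=OJ$ and $\tilde R=ORO^T$ on $(s,t)$. If moreover isometries $\tilde P_r$
satisfy \eqref{eq:frame} with the fields $\tilde J_\sigma$, then
$P_rJ(r)=\tilde P_r\tilde J(r)$, so $P_r=\tilde P_rO$. Letting $(s,t)$ exhaust
$(0,1)$, and using the compactness of the orthogonal group, we obtain the
uniqueness statements in (i) and (ii).

We turn to (iii). By \eqref{eq:sandwich} and \eqref{eq:hinge}, the differential of
$u_t$ at $\gamma(t)$ is $\langle\dot\gamma(t),\cdot\rangle$. So for $t\in T$ there
is a symmetric matrix $S_t$ such that, if $\log_{\gamma(t)}y=P_tb$,
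\begin{equation}\label{eq:hess}
u_t(y)=u_t(\gamma(t))+e\cdot b+\tfrac12\,b\cdot(U(t)+S_t)b+o(|b|^2).
\end{equation}
Here $U(t)$ is well defined, because $t$ is not an atom of $R$. Let $x,y,J$ be as
in the statement. Writing $J=Y\beta$ we have $Y\beta'=J'-UJ$, so
\eqref{eq:expansion} and \eqref{eq:log} give
\[
2E_{s,t}(x,y)=\int_s^t|J'-UJ|^2\,dr+o(|a|^2+|b|^2).
\]
An integration by parts, based on \eqref{eq:riccati}, shows that this integral
equals
\[
\mathcal I(J)-b\cdot U(t)b+a\cdot U(s)a,\qquad
\mathcal I(J):=\int_s^t|J'|^2\,dr-\int_s^tJ\cdot dR\,J.
\]
Since $c_{s,t}(x,y)=E_{s,t}(x,y)+u_t(y)-u_s(x)$, we obtain \eqref{eq:second} with
the additional term $b\cdot S_tb-a\cdot S_sa$ on the right-hand side.

It remains to show that $S$ vanishes on $T$. Take $x=\gamma(s)$, so that $a=0$, and
set $h:=t-s$. Comparing the expansion just obtained with \eqref{eq:hinge}, we get
\[
\mathcal I(J)+b\cdot S_tb\le(1+Ch^2)\,\frac{|b|^2}{h}\qquad\text{for all }b\in\R^n.
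\]
On the other hand $|J|\le C|b|$ on $[s,t]$ by \eqref{eq:beta}, so the
Cauchy--Schwarz inequality gives
\[
\mathcal I(J)\ge\frac{|b|^2}{h}-C\,|R|\bigl((s,t)\bigr)\,|b|^2.
\]
Letting $s\uparrow t$ within $T$, we find $S_t\le0$. The same argument with $b=0$
and $t\downarrow s$ gives $S_s\ge0$. Hence $S=0$ on $T$, and the proof is complete.
\end{proof}

\begin{remark}
The proof extends to Alexandrov spaces the description of optimal transport by
Jacobi fields given in \cite{CMS}. Indeed, for $s,t\in T$ the map
$\eta(s)\mapsto\eta(t)$ has differential $P_tY(t)Y(s)^{-1}P_s^{-1}$ at $\gamma(s)$,
and $Y''+RY=0$. By \eqref{eq:hess}, the Hessian of the potential $u_t$ at
$\gamma(t)$ is $U(t)$ in the frame $P_t$, and it solves the matrix Riccati equation
\eqref{eq:riccati}.
\end{remark}

\section{Differentiability of the geodesic flow}\label{sec:flow}

Here we use $d^2$ as a generating function for the flow. The second
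differentiability of $d^2$ on $X\times X$ is also at the basis of the Liouville
theorem in \cite{KLP}.

\begin{lemma}[Null sets of endpoints]\label{lem:null}
Let $Z\subset X\times X$ be a Borel null set and let $0<h<h'$. The vectors
$v\in\cG$ such that $\gamma_v$ is a segment on $[0,h']$ and
$(\gamma_v(0),\gamma_v(h))\in Z$ form a set of Liouville measure zero.
\end{lemma}

\begin{proof}
Fix $\ell>0$ and a regular point $x$ whose slice $Z_x$ is null. Let $W$ be the set
of $v\in T_x$, with $|v|\le\ell$, which are the initial velocity of a segment on
$[0,h']$ lying in $Z_x$ at time $h$. By Fubini's theorem it is enough to show that
the Lebesgue measure $|W|$ is zero.

By Lemma~\ref{lem:lip}, applied to the segments issuing from $x$, the set
$\exp_x(rW)$ is null for every $r\in(0,h)$. The map $\exp_x$ sends the initial
velocities of the segments on $[0,1]$ of length at most $r\ell$ onto
$\overline B(x,r\ell)$, and by \eqref{eq:exp} it is $(1+Cr^2)$-Lipschitz on this
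set. Therefore
\[
\cH^n(B(x,r\ell))\le(1+Cr^2)^n\,r^n\,(\omega_n\ell^n-|W|),
\]
where $\omega_n$ is the volume of the unit ball. Since $\cH^n$ has density one at
$x$, letting $r\to0$ we get $|W|=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
\emph{Step 1: The momenta of segments.} The product $X\times X$ is an Alexandrov
space. On it $d^2$ is semiconcave, being twice the squared distance from the
diagonal. Let $\chi,\bar\chi$ be charts of $X$, and let $\Theta$ be a chart of
$X\times X$ at a regular point, all as in Theorem~\ref{thm:structure}(iii). Then
$d^2\circ\Theta^{-1}$ and $(\chi\times\bar\chi)\circ\Theta^{-1}$ are $DC$. In
finite dimension the inverse of a bi-Lipschitz $DC$ homeomorphism between open sets
is $DC$, and so is a composition of $DC$ maps \cite{VZ}. Thus $d^2$, read in
$\chi\times\bar\chi$, is a $DC$ function $F$ near every pair of regular points.

By Alexandrov's theorem, the subdifferential of a convex function has a first order
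expansion at almost every point \cite[Theorem 14.25]{V}. Hence, outside a Borel
null set $Z\subset X\times X$ and for all pairs of charts, the one-sided
directional derivatives of $F$ satisfy
\begin{equation}\label{eq:alex}
F'(z;\zeta)=\bigl(\nabla F(z_0)+\nabla^2F(z_0)(z-z_0)\bigr)\cdot\zeta
+o(|z-z_0|)\,|\zeta|
\end{equation}
as $z\to z_0$, with $\nabla^2F(z_0)$ symmetric.

Write $\gamma=\gamma_v$. Call $[s,t]$ \emph{admissible} if $s<t$ belong to
$\mathbb Q\cup\{t_0\}$ and $\gamma$ is a segment on a neighborhood of $[s,t]$. By
Lemma~\ref{lem:null} and Theorem~\ref{thm:typical}(ii), for almost every $v$ we
have $(\gamma(s),\gamma(t))\notin Z$ for all admissible intervals. We fix such a
$v$.

Let $[s,t]$ be admissible. For a geodesic on $[s,t]$, we denote by $(x,p)$ and
$(y,q)$ its coordinates at the times $s$ and $t$, minus the corresponding
coordinates of $\gamma$. Suppose that this geodesic is a segment with regular
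initial point. By \eqref{eq:hinge}, the opposite of its initial momentum is a
supergradient of $c_{s,t}$ in the first variable. Applying \eqref{eq:alex} in the
directions $(\pm\zeta,0)$, and subtracting the resulting identity for $\gamma$, we
obtain
\begin{equation}\label{eq:p}
p=-Ax-By+o(|x|+|y|).
\end{equation}
In the same way, for segments with regular final point,
\begin{equation}\label{eq:q}
q=B^Tx+\bar Ay+o(|x|+|y|).
\end{equation}
Here $A$, $B$, $\bar A$ are the blocks of the Hessian of $c_{s,t}$ at
$(\gamma(s),\gamma(t))$, so that $A$ and $\bar A$ are symmetric. When $x=0$,
\eqref{eq:exp} gives $|y|\le C|p|$. Hence $B$ is invertible.

\medskip
\emph{Step 2: Arbitrary geodesics.} Let $\sigma$ be any geodesic on $[s,t]$ with
regular initial point, and let $\eps:=|x|+|p|$ be small. Let $\bar\sigma$ be a
segment from $\sigma(s)$ to the point with coordinate $-B^{-1}(p+Ax)$. By
\eqref{eq:p}, the initial momenta of $\sigma$ and $\bar\sigma$ differ by $o(\eps)$.
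Thus, by \eqref{eq:exp},
\begin{equation}\label{eq:shadow}
\max_{[s,t]}d(\sigma,\bar\sigma)=o(\eps),\qquad y=-B^{-1}(p+Ax)+o(\eps).
\end{equation}

Assume now that $\sigma$ is defined on $\R$. We claim that $q\to0$ as $\eps\to0$.
Choose an admissible interval $[s,t']$ with $t'>t$. Since $\gamma$ is the only
segment joining $\gamma(s)$ to $\gamma(t')$, \eqref{eq:shadow} on this interval
shows that $\sigma\to\gamma$ uniformly on $[s,t']$. Near $t$ the coordinates of
$\sigma$ are uniformly semiconcave functions of time, and those of $\gamma$ are
differentiable at $t$. So the derivatives at $t$ converge, and the claim follows
from the continuity of the scalar product in Theorem~\ref{thm:structure}(iii).

We can therefore repeat the proof of \eqref{eq:shadow} backwards in time, using
\eqref{eq:q}. This gives $q=B^Tx+\bar Ay+o(|y|+|q|)$, whence $q=O(\eps)$ and
\[
q=B^Tx+\bar Ay+o(\eps).
\]
Together with \eqref{eq:shadow}, this shows that $\Phi_{t-s}$ is differentiable at
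$\Phi_s(v)$, and that its differential $(x,p)\mapsto(y,q)$ is defined by the linear
parts of \eqref{eq:p} and \eqref{eq:q}. It is symplectic, because $A$ and $\bar A$
are symmetric. The same holds for $\Phi_{s-t}$ at $\Phi_t(v)$. By the chain rule,
$\Phi_r$ has a symplectic differential at $v$ for every
$r\in\mathbb Q\cup\{t_0\}$.

\medskip
\emph{Step 3: The Jacobi equation.} Let $[s,t]$ be admissible with rational
endpoints, and choose another such interval $[s',t']$ with $s'<s<t<t'$. Up to an
affine change of time, the segments on $[s',t']$ issuing from $\gamma(s')$ with
speed at most $|v|+1$ form a monotone family. By \eqref{eq:p} and
\eqref{eq:shadow}, the position of a member of this family at a rational time
$r\in(s',t')$ is, to first order at $\gamma$, an invertible linear function of its
final point. This final point ranges over a neighborhood of $\gamma(t')$. So the
family is differentiable at $\gamma$, and $D_\gamma$ contains all rational times.

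Proposition~\ref{prop:jacobi} provides $R$, $e$ and $P_r$ on $(s',t')$. For
$w\in\R^{2n}$, let $J_w\in\cJ_R$ be the field such that $P_sJ_w(s)$ and $P_tJ_w(t)$
are the derivatives in the direction $w$ of the positions at the times $s$ and $t$.
Since $B$ is invertible, $w\mapsto J_w$ is an isomorphism. By \eqref{eq:shadow}, on
$[s,t]$ the geodesic $\gamma_{v_1}$ stays within distance $o(|v_1-v|)$ of a segment
$\bar\sigma$, and by \eqref{eq:frame} we have
$J_{\bar\sigma}=J_{v_1-v}+o(|v_1-v|)$. Hence \eqref{eq:def} gives \eqref{eq:flow}
on $[s,t]$. Moreover, at every rational $r\in[s,t]$, the vector $P_rJ_w(r)$ is the
derivative of the position in the direction $w$.

Finally, we cover $\R$ by a chain of such intervals in which only consecutive ones
meet, and do so in a nondegenerate interval. On an overlap, the two fields $J_w$
have the same norm by \eqref{eq:flow}. By Lemma~\ref{lem:unique} they differ by a
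constant orthogonal matrix, which conjugates the two measures. It also relates the
two frames $P_r$, and hence the two vectors $e$. After rotating the intervals one
at a time, the local objects agree on the overlaps and define $R$, $e$ and $J_w$ on
the whole line.
\end{proof}

\end{document}
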